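\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theoi}{Theorem}
\newtheorem*{coroi}{Corollary}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bM}{\mathbf M}
\newcommand{\bb}{\mathbf b}
\newcommand{\cM}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cN}{\mathcal N}
\newcommand{\cI}{\mathcal I}
\newcommand{\fS}{\mathfrak S}
\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
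\DeclareMathOperator{\DR}{DR}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Spec}{Spec}
\newenvironment{prf}{\par\noindent Proof: }{\hfill$\Box$\par\medskip}

\begin{document}

\title[Local systems come from curves and rigid local systems]{Local systems on a projective manifold come from curves and from rigid local systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $X$ be a connected complex projective manifold of dimension $n$, let $o\in X$, and let $\bM$ be the moduli scheme of irreducible local systems of rank $r$ on $X$. The local structure of $\bM$ is well understood. Its germs are quadratic cones, by Goldman and Millson \cite{GM}. Eyssidieux and Simpson \cite{ES} showed that the universal local system on the infinitesimal neighborhoods of a variation of Hodge structure is a variation of mixed Hodge structure. The global question is where the points of $\bM$ come from.

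For isolated points there is a conjectural answer. Call a local system on a quasi-projective manifold \emph{rigid} if it is irreducible, has determinant of finite order and quasi-unipotent monodromy at infinity, and admits no deformation fixing the determinant and the conjugacy classes at infinity. Simpson conjectured that rigid local systems are of geometric origin \cite{Sim92}. See \cite{Katz,CS,LS,EG,Fae} for results in this direction.

For the other points, the basic source is curves. In rank one everything comes from the Albanese variety. In rank two, a Zariski dense local system which is not rigid comes from an orbicurve \cite{CS}, and this has recently been refined to a description of the jump loci \cite{Tran}. In higher rank one has factorization theorems \cite{Zuo}, but Simpson \cite{Sim93} built families which factor neither through curves nor through abelian varieties. They are higher direct images of simpler local systems. One is thus led to ask whether \emph{all} local systems are obtained from local systems on curves and rigid ones by pull-back, tensor product and direct image; compare \cite{Sim04} and \cite[\S6]{Litt}. We prove that they are, in every rank and every dimension.

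\begin{theoi}\label{main}
Let $M$ be an irreducible component of $\bM$ of positive dimension. Let $C\subset X$ be a smooth connected projective curve such that $\pi_1(C)\to\pi_1(X)$ is onto. There exist:
\begin{enumerate}
\item a rigid local system $\LL$ on the complement of a hypersurface in a projective space $\PP^\vee$,
\item a projective manifold $Z$, a smooth morphism $f:Z\to X$, and morphisms $q:Z\to\PP^\vee$ and $c_1,\dots,c_m:Z\to C$,
\item a dense Zariski open subset $U\subset X$,
\end{enumerate}
such that, for every $V\in M$, the restriction $V|_U$ is a subquotient of the local system
$$\bigoplus_k R^kf_*\big(q^*\IC(\LL)\otimes c_1^*V^\vee\otimes\dots\otimes c_m^*V^\vee\big)\big|_U .$$
\end{theoi}

Here $\IC(\LL)$ is the intersection complex. The data (1)--(3) do not depend on $V$, which enters the formula only through its restriction to the curve. Like every rigid local system, $\LL$ is a direct factor of a polarizable rational variation of Hodge structure (see \cite[\S4]{Sim92}, \cite[Ch.~10]{Moc1}, \cite[\S8]{CS}). The theorem reduces the construction of all local systems to Simpson's conjecture on the rigid ones.

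\begin{coroi}
Assume that rigid local systems on quasi-projective manifolds are of geometric origin. Then every irreducible local system on $X$ is, over a dense Zariski open set, a subquotient of some $R^kf_*(c_1^*L_1\otimes\dots\otimes c_m^*L_m)$, where $Z$ is a projective manifold, $f:Z\to X$ and $c_i:Z\to C$ are morphisms, and the $L_i$ are local systems on $C$.
\end{coroi}

The rigid local system is the Radon transform of a $\cD$-module on a power of $X$, whose existence is our second result.

\begin{theoi}\label{kernel}
The dimension of $M$ is an even number $2g$. For every large multiple $a$ of $r$, there is a simple $\fS_a$-equivariant regular holonomic $\cD$-module $N$ on $X^a$ such that, for general $V\in M$,
$$\Ext^i(N,V^{\boxtimes a})^{\fS_a}=0\quad (i<g),\qquad \dim\Ext^g(N,V^{\boxtimes a})^{\fS_a}=1 .$$
Only countably many simple equivariant holonomic modules with a given characteristic variety have this property.
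\end{theoi}

We extract $N$ from the coherent cohomology of the universal connection over $M$. In rank one this is the Fourier transform of Laumon and Rothstein \cite{Lau,Rot}. For curves, such cohomology groups were studied by Frenkel and Teleman \cite{FT}. The use of high symmetric powers is borrowed from the geometric Langlands program \cite{FGV}. Kernels which reproduce a whole family of local systems, and should be of geometric origin, were considered by Kontsevich \cite{Kon} and Kontsevich--Odesskii \cite{KO}.

The main difficulty is that nothing like coherence is available for this cohomology, because spectral varieties can be reducible and nonreduced. We get around it with $p$-supports, as used in \cite{BB,Bit}. Rigidity then comes from the Goldman--Millson description of the universal deformation.

Section 1 fixes notation. Section 2 studies the Hitchin map of $M$ in characteristic $0$ and $p$. Theorem \ref{kernel} is proved in section 3 and Theorem \ref{main} in section 4.

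\section{Basic definitions}

Our data are always defined over a countable field. We therefore pass freely between geometric generic points and very general complex points.

\subsection{Moduli spaces}

We only use the open parts of Simpson's moduli spaces which parametrize irreducible, or stable, objects. Unless otherwise stated, $\bM=M_{dR}$ has the de Rham algebraic structure and may be nonreduced. We need three facts.
\begin{enumerate}[(M1)]
\item The analytic spaces attached to $M_{dR}$ and $M_B$ are isomorphic \cite{Sim94}.
\item The space $M_{Hod}$ of $\hbar$-connections has a $\Gm$-equivariant map $\hbar$ to $\mathbb A^1$, with fibers $M_{Dol}$ and $M_{dR}$ at $0$ and $1$. This map is \'etale locally a product. The preferred sections give a homeomorphism $M_{Hod}\simeq M_{dR}\times\mathbb A^1$ \cite[\S4 and Thm.~9.1]{Sim97}.
\item The formal germ of $M_{dR}$ or $M_{Dol}$ at a point $V$ is that of the cone $\{u\in H^1(X,\End V):[u,u]=0\}$, taken in de Rham or Dolbeault cohomology \cite{GM}, \cite[\S10]{Sim94}.
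\end{enumerate}

Give $M$ its reduced structure. Let $\eta$ be its generic point and $M^{sm}$ its intersection with the smooth locus of $\bM_{red}$. Along the preferred section through a point of $M^{sm}$, the space $M_{Hod}$ is a topological manifold, hence locally irreducible. So this section lies in the closure of $\Gm\cdot M$. By (M2), the closure contains a connected component $\cM_0$ of the smooth locus of $(M_{Dol})_{red}$, and
$$\cM=\cM_0\cup\Gm\cdot M^{sm}$$
is an irreducible variety, smooth over $\mathbb A^1$.

Let $a$ be a multiple of $r$. Put $Y=X^a$, $d=na$ and $\fS=\fS_a$. A universal family $\cV$ exists \'etale locally on $M_{Hod}$, up to a twist by a line bundle. Hence
$$\cW=\cV^{\boxtimes a}\otimes(\det\cV_o)^{-a/r}$$
is a well defined $\fS$-equivariant bundle on $M_{Hod}\times Y$, with an $\hbar$-connection along $Y$.

\subsection{$\cD$-modules and $p$-supports}

All $\cD$-modules are quasi-coherent. On a smooth variety $Z$, the complex $\DR(Q)$ is placed in degrees $[-\dim Z,0]$, and $\DD$ denotes duality. We use the hard Lefschetz and decomposition theorems for semisimple holonomic modules, due to Mochizuki \cite{Moc2}.

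In characteristic $p$, the sheaf $\cO_Z$ and the $p$-curvature operators $\partial^p-\partial^{[p]}$ generate a commutative subalgebra of the crystalline ring $\cD_Z$. Its spectrum $\TT Z$ is the total space of $\mathrm{Fr}^*\Omega^1_Z$. It is finite and radicial over the spectrum of the center, over which $\cD_Z$ is an Azumaya algebra \cite{BB}. We write $\supp Q\subset\TT Z$ for the support of a module $Q$.

Data of finite type in characteristic zero can be spread out over a finitely generated ring. A property holds \emph{in almost every reduction} if it holds at all geometric points $\kappa$ of positive characteristic of a dense open subset of the spectrum of this ring. This does not depend on the model. By generic flatness applied to good filtrations, kernels, cokernels, $\mathcal Ext$ sheaves and proper direct images of coherent modules commute with almost every reduction.

\begin{lem}\label{psupp}
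The following hold in almost every reduction.
\begin{enumerate}
\item Let $Q$ be coherent on $Z$. Then $\supp\DD Q\subset-\supp Q$. If $Q$ is holonomic, $\dim\supp Q\le\dim Z$. If $Q$ has no nonzero holonomic submodule, every component of $\supp Q$ has dimension $>\dim Z$.
\item Let $Q$ be coherent on $X\times Z$, let $V$ be an absolutely irreducible flat bundle on $X$, and put $Q^j=\mathcal H^j\mathrm{pr}_{Z*}(Q\otimes V^\vee)$. If $\zeta\in\supp Q^j$, the set
$$\{\xi\in\supp V:(\xi,\zeta)\in\supp Q\}$$
is nonempty and has dimension $\ge j$. If $j=n$, it is all of $\supp V$.
\end{enumerate}
\end{lem}
\begin{prf}
(1) This is as in \cite{Bit}. The sheaves $\mathcal Ext^i(Q,\cD)$ are supported in $\supp Q$. The center is regular, so a component of codimension $c$ forces $\mathcal Ext^c\ne0$. In characteristic zero, $\mathcal Ext^i=0$ for $i>\dim Z$. For holonomic $Q$ it also vanishes for $i<\dim Z$. In general $\mathcal Ext^{\dim Z}$ is dual to the largest holonomic submodule of $Q$.

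(2) The de Rham complex of $Q\otimes V^\vee$ along $X$ lies in degrees $\le0$ and is linear over the center. Its cohomology sheaves are coherent and supported on $\supp Q\cap(\supp V\times\TT Z)$, which is proper over $\TT Z$. Their higher direct images vanish above the dimension of the fibers. This gives the first assertion.

In characteristic zero one has $\Hom(Q,V\boxtimes Q')=\Hom(Q^n,Q')$ for every $Q'$. As $V$ is absolutely irreducible, the image of $Q\to V\boxtimes Q^n$ has the form $V\boxtimes Q'$, and the universal property forces $Q'=Q^n$. This surjection survives in almost every reduction.
\end{prf}

\section{The Hitchin map of a component}

Let $h$ be the Hitchin map on $\cM_0$, let $B$ be the closure of its image, and put $g=\dim B$. For $b\in B$, let $\Sigma_b\subset T^*X$ be the reduced spectral variety. It is finite over $X$, of pure dimension $n$, and has at most $r$ components.

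\subsection{The generic fiber}

The next lemma reflects the hyperk\"ahler nature of the moduli space, for which see \cite{Ver}.

\begin{lem}\label{iso}
The general fiber of $h$ has dimension at most $g$.
\end{lem}
\begin{prf}
Let $(E,\theta)\in\cM_0$ carry its harmonic metric, and put $D''=\bar\partial+\theta$, $D'=\partial+\theta^*$. By (M3) and the $D'D''$-lemma, the tangent space of $\cM_0$ is the set of harmonic $\End E$-valued one-forms $u$ with $[u,u]\in\mathrm{Im}\,D'D''$. For $\beta$ of type $(s,t)$, put $j(\beta\otimes e)=(-1)^s\bar\beta\otimes(-e^*)$. This antilinear operator respects the bracket and satisfies $jD''=D'j$, $jD'=-D''j$. So it preserves the tangent space.

Let $C'$ be a smooth complete intersection curve for the polarization, and put $\Omega(u,u')=\int_{C'}\mathrm{tr}(u\wedge u')$. Then $\Omega(u,ju)$ is a nonzero multiple of $\|u\|^2$. Hence $\Omega$ is nondegenerate on $\cM_0$.

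It remains to see that the fibers are isotropic. Take a family with constant characteristic polynomial, and pull it back to a ramified cover of $C'$ on which the eigenvalues are single valued. After shrinking the base, it has a full flag of Higgs subbundles. The trace only sees the graded pieces. These are Higgs line bundles with constant Higgs field, on which $\Omega$ vanishes.
\end{prf}

Let $\lambda$ be the Liouville form of $T^*X$. It is closed on a resolution of any projective subvariety. Over a dense open subset of $B$, choose a smooth family of resolutions $\tilde\Sigma_b\to\Sigma_b$. For $v\in T_bB$ and a local lift $\tilde v$ of $v$, the form
$$\varphi_v=(\iota_{\tilde v}d\lambda)|_{\tilde\Sigma_b}\in H^0(\tilde\Sigma_b,\Omega^1)$$
does not depend on the lift.

\begin{lem}\label{phi}
For general $b$, the map $v\mapsto\varphi_v$ is injective, and the class of $\varphi_v$ comes from $H^1(\Sigma_b,\C)$.
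\end{lem}
\begin{prf}
The variety $\Sigma_b$ is Lagrangian. If $\varphi_v=0$, then $\tilde v$ is tangent to it. So the eigenvalues are stationary to first order, and $v=0$.

The form $d\lambda$ vanishes on every subvariety of $\Sigma_b$. By Stokes' formula for semialgebraic chains, $[\lambda]$ comes from $H^1(\Sigma_b,\C)$. The images of these groups in $H^1(\tilde\Sigma_b,\C)$ form a local subsystem over a dense open subset of $B$. Finally, $[\varphi_v]$ is the Gauss--Manin derivative of $[\lambda]$ along $v$.
\end{prf}

\begin{prop}\label{abelian}
One has $\dim M=2g$. The generic fiber $\cA$ of $h$ is proper, and its geometric components are abelian varieties of dimension $g$.
\end{prop}
\begin{prf}
Take $b$ general. A rank one local system $L$ on $\Sigma_b$ extends to a neighborhood in $T^*X$. Assume it lies in the identity component of the group of such local systems. View Higgs bundles as sheaves on $T^*X$. Tensoring by $L$ preserves local freeness on $X$, Chern classes and stability. So it defines an automorphism of the part of $M_{Dol}^{an}$ lying over a neighborhood of $b$. In particular the identity component acts holomorphically on the smooth variety $h^{-1}(b)\subset\cM_0$.

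Suppose $E\otimes L\simeq E$. Pull back to $\tilde\Sigma_b$, divide by torsion and take determinants. This shows that $L^{r!}$ is a trivial line bundle on $\tilde\Sigma_b$. Thus the orbits of the compact torus of unitary local systems have real dimension at least that of the image of $H^1(\Sigma_b,\mathbb R)$ in $H^1(\tilde\Sigma_b,\mathbb R)$. By Lemma \ref{phi}, this is at least $2g$. By Lemma \ref{iso}, equality holds and the orbits are open. So the components of $h^{-1}(b)$ are compact, and homogeneous under a commutative complex Lie group.
\end{prf}

In particular $g\ge1$. Let now $b$ be the geometric generic point of $B$, let $\Sigma=\Sigma_b$, and let $A$ be a component of $h^{-1}(b)$. For $\ell\in\Pic^0(A)$, let $\Theta_\ell\subset\Sigma^a\subset T^*Y$ be the support of the complex $\RG(A,\ell\otimes\cW)$.

\begin{prop}\label{theta}
\begin{enumerate}
\item Let $S\subset\Theta_\ell$ be irreducible and closed. Assume that its projection to some $\Sigma^I$, $I\subset\{1,\dots,a\}$, is a product of components of $\Sigma$ in which each component occurs at least $g$ times. Then $\dim S\le d-g$.
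\item A closed isotropic subvariety $\Lambda\subset T^*Y$, defined over $\C$, meets $\Theta_\ell$ for only finitely many $\ell$.
\end{enumerate}
\end{prop}
\begin{prf}
We take $b$ very general. For $z\in\Sigma^a$, let $\cW_z$ be the generalized eigenspace of the Higgs field at $z$. It is a vector bundle on $A$, and $z\in\Theta_\ell$ if and only if $H^*(A,\ell\otimes\cW_z)\ne0$.

Let $E\in A$, and let $P$ be the identity component of a rigidified Picard scheme of the scheme-theoretic support of $E$ in $T^*X$ \cite[Ch.~8]{BLR}. The map $L\mapsto E\otimes L$ is a surjective morphism $\pi:P\to A$. Let $P'$ be the identity component of the stabilizer of $E$, and $\tilde A=P/P'$. By the previous proof, $\tilde A\to A$ is an isogeny and $\tilde A\to\Pic^0(\tilde\Sigma)$ has finite kernel. Moreover $H_1(\tilde A,\C)\subset H^1(\tilde\Sigma,\C)$ is spanned by the $\varphi_v$ and their conjugates. Restricting Poincar\'e bundles and summing over the factors gives
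$$\alpha:\tilde\Sigma^a\to\Pic^0(\tilde A).$$
The invariant one-forms pull back by $\alpha$ to the forms $\sum_i\mathrm{pr}_i^*\varphi_v$.

Tensoring by a fixed $L$ does not change the isomorphism class of $\cW_z$. So $\cW_z$ is translation invariant. By \cite{Muk1}, it is a sum of bundles $\ell'\otimes U$ with $\ell'\in\Pic^0(A)$ and $U$ unipotent. Each such $\ell'$ is both a subbundle and a quotient of $\cW_z$, and $z\in\Theta_\ell$ exactly when $\ell^{-1}$ is one of them. On the other hand, for $z$ in a fixed component of $\tilde\Sigma^a$, the bundle $\pi^*\cW_z$ is an iterated extension of copies of one line bundle. This line bundle is the pull-back of $\alpha(z)$, twisted by a line bundle independent of $z$.

Let $z,z'$ lie in this component, with $z\in\Theta_\ell$ and $z'\in\Theta_{\ell'}$. We find that
$$\ell+\alpha(z)-\ell'-\alpha(z')\in\Pic^0(\tilde A)$$
has a nonzero section after pull-back to $P$. The commutative group $P'$ has an eigenvector among these sections. Hence this class belongs to the countable group defined by the characters of $P'$. The set of pairs $(\ell,z)$ with $z\in\Theta_\ell$ is Zariski closed. It follows that $\ell+\alpha(z)$ takes only finitely many values on it.

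(1) Lift $S$ to an irreducible $\tilde S\subset\tilde\Sigma^a$. Then $\alpha$ is constant on $\tilde S$. No nonzero $\varphi_v$ vanishes at $g$ general points of each component of $\tilde\Sigma$. So $\alpha$ is a submersion at the general point of $\tilde S$, and $\dim\tilde S\le d-g$.

(2) Let $S$ be a component of the preimage of $\Lambda$ in $\tilde\Sigma^a$. Since $b$ is very general, $S$ moves with $b$ in a family which maps to $\Lambda$. The symplectic form of $T^*Y$ vanishes on this family. Contracting with a lift of $v$ gives $\sum_i\mathrm{pr}_i^*\varphi_v|_S=0$ for all $v$. So $\alpha$ is constant on $S$.
\end{prf}

\begin{defi}
An open set $\cM^\circ\subset\cM$ is \emph{admissible} if it is $\Gm$-stable and contains $\cA$. Its fiber at $\hbar=1$ is denoted by $M^\circ$. A $\Gm$-equivariant line bundle $F$ on such an open set is \emph{admissible} if $F|_A\in\Pic^0(A)$.
\end{defi}

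\subsection{The generic fiber in characteristic $p$}

We fix an admissible $F$ on $\cM^\circ$. All statements in this subsection concern almost every reduction $\kappa$.

The characteristic polynomial of the $p$-curvature defines a morphism $h_p$ on $\cM^\circ$, as in \cite{LP}. On $\hbar=0$ it is the composite of $h$ with a finite radicial map. Let $\bb$ be the value of $h_p$ at the generic point of $M^\circ$, and let $A_p\subset M^\circ$ be the fiber over $\bb$. Let $\Sigma_{\bb}\subset\TT X$ be the support of the corresponding connections, taken over an algebraic closure of $\kappa(\bb)$. It has at most $r$ components, all of dimension $n$, and it determines $\bb$ up to finitely many choices.

\begin{lem}\label{proper}
The field $\kappa(\bb)$ has transcendence degree $g$ over $\kappa$. The integral scheme $A_p$ is proper of dimension $g$ over $\kappa(\bb)$, and does not depend on $\cM^\circ$. There is a proper flat family over a discrete valuation ring $R$, obtained by localizing $\cM^\circ$, whose closed fiber is $\cA$ and whose generic fiber is $A_p\otimes_{\kappa(\bb)}\kappa(\bb)(\hbar)$.
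\end{lem}
\begin{prf}
Extend $(h_p,\hbar)$ to a morphism from a normal projective compactification $\bar\cM$ of $\cM^\circ$ to a projective variety. Let $\bar\cM\to\mathcal B$ be its Stein factorization. The scheme $\cA$ is irreducible and proper, and it is set-theoretically a fiber of $(h_p,\hbar)$ in $\cM^\circ$. So it is open and closed in the corresponding fiber of $\bar\cM$, and it is the whole fiber over a point $\beta\in\mathcal B$. Hence $\bar\cM=\cM^\circ$ over a neighborhood of $\beta$.

Near $\beta$, the zero set of $\hbar$ is the closure of $\beta$. Therefore $R=\cO_{\mathcal B,\beta}$ is a discrete valuation ring and $\dim\mathcal B=g+1$. The description of the generic fiber follows from $\Gm$-equivariance. Being proper, $A_p$ does not change when $\cM^\circ$ shrinks.
\end{prf}

A point of $\Sigma_{\bb}^a$ need not determine $\bb$, since some components of $\Sigma_{\bb}$ may not move with $\bb$. We single out points which do.

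\begin{defi}
A tuple $(\xi_i)_{i\in I}$ is \emph{standard} if it consists of generic points of components of $\Sigma_{\bb}$, independent over $\kappa(\bb)$, and each component is used at least $rg+1$ times. A point of $\Sigma_{\bb}^a$ is \emph{full} if it has a standard subtuple. The images of such points in the $\kappa$-scheme $\TT Y$ are also called full.
\end{defi}

Let $\bar M$ be a smooth projective compactification of $M^\circ$ whose boundary is a divisor. Let $\cI\subset\bar M\times\TT Y$ be the closure of the support of $\cW$, and let $W\subset\TT Y$ be its image. Every component of $\cI$ dominates $\bar M$.

\begin{lem}\label{full}
Let $\xi\in W$ be a point whose projection $\xi_I$ is the image of a standard tuple. Then $\trdeg\kappa(\xi_I)=n|I|+g$. For every $(m,\xi)\in\cI$, the point $m$ lies in $A_p$, the point $h_p(m)$ is algebraic over $\kappa(\xi_I)$, and $\xi_I$ is standard with respect to $h_p(m)$. In particular $\xi$ and all its generizations in $W$ are full.
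\end{lem}
\begin{prf}
Let $\xi_I$ be standard with respect to $\bb$. We pick indices of $I$ one at a time. Let $k$ be the algebraic closure of the field generated by the points already picked. If $\bb$ is not defined over $k$, then neither is some component of $\Sigma_{\bb}$. A new generic point of this component has transcendence degree $>n$ over $k$ and $n$ over $k(\bb)$. Adding it lowers the transcendence degree of $\bb$. After at most $g$ steps we obtain $I_1\subset I$ such that $\bb$ is algebraic over $\kappa(\xi_{I_1})$. This proves the first assertion, for $I$ and for $I_1$.

The point $(m,\xi)$ is a specialization of a point $(m',\xi')\in\cI$ with $m'$ generic. Since
$$\trdeg\kappa(h_p(m'),\xi'_I)\le n|I|+g=\trdeg\kappa(\xi_I),$$
we have $\xi'_I=\xi_I$, and $h_p(m')$ is algebraic over $\kappa(\xi_I)$. A valuation ring realizing the specialization therefore contains the field $\kappa(h_p(m'))$. As $A_p$ is proper, $m\in A_p$.

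The same count shows that $\bb'=h_p(m)$ is algebraic over $\kappa(\xi_{I_1})$. For $i\in I\setminus I_1$, the locus of $\xi_i$ over the algebraic closure of this field is a component of $\Sigma_{\bb}$, and it is contained in $\Sigma_{\bb'}$. Every component of $\Sigma_{\bb}$ occurs in this way. Both varieties have the same number of components, so they are equal, and $\xi_I$ is standard for $\bb'$. Finally, a generization of $\xi$ in $W$ has the same projection $\xi_I$, again by the bound on transcendence degrees.
\end{prf}

\begin{prop}\label{bound}
A full point in the support of $\RG(A_p,F\otimes\cW)$ has transcendence degree at most $d-g$ over $\kappa(\bb)$.
\end{prop}
\begin{prf}
Take the direct image of $F\otimes\cW$ along the family of Lemma \ref{proper}. It is a coherent complex on $\TT Y_R$, whose support is finite over $Y_R$. By base change, the closed fiber of this support is the union of the sets $\Theta_{F|_A}$, up to the radicial map $T^*Y\to\TT Y$.

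Let $S$ be the locus of the full point in the geometric generic fiber, and $S_0$ its specialization after a finite extension of $R$. Then $S_0$ has pure dimension $\dim S$. It maps onto a product, indexed by $I$, of specializations of components of $\Sigma_{\bb}$. These specializations cover $\Sigma$, which has at most $r$ components, and each of them occurs at least $rg$ times. So some component of $S_0$ satisfies the hypothesis of Proposition \ref{theta}(1). The conclusion of that proposition concerns the components of one closed set, so it holds in almost every reduction.
\end{prf}

\section{The kernel attached to a component}

From now on $a=a_1+a_2$ is a multiple of $r$, with
$$a_1=r(rg+1),\qquad a_2\ge2g+3 .$$

\subsection{A vanishing theorem}

For a complex $Q$ of $\cD_Y$-modules, define the $\C(M)$-vector space
$$\tau_i(Q)=H^{d-i}\big(Y,\DR(Q\otimes\cW_\eta^\vee)\big).$$
By Poincar\'e duality, its dual is $\Hom(Q,\cW_\eta[i])$.

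\begin{defi}
A coherent $\cD_Y$-module is \emph{negligible} if, in almost every reduction, its support contains no full point. An arbitrary module is negligible if all its coherent submodules are.
\end{defi}

Negligible modules form a Serre subcategory.

\begin{prop}\label{gv}
Let $Q$ be coherent, and assume $\tau_i(Q)\neq0$ for some $i\le a-a_1$. In almost every reduction, $\supp Q$ contains a full point of transcendence degree at least $d+g-i$ over $\kappa$. Consequently $\tau_i$ vanishes on negligible modules for $i\le a_2$, and on holonomic modules for $i<g$.
\end{prop}
\begin{prf}
Let $V$ be the generic connection, over a finite extension of $\C(M)$. It is absolutely irreducible. We integrate one factor of $Y$ at a time. The Leray spectral sequences give integers $j_k\le n$, with sum $d-i$, such that the modules
$$Q_0=Q,\qquad Q_k=\mathcal H^{j_k}\mathrm{pr}_*(Q_{k-1}\otimes V^\vee)\quad\text{on }X^{a-k}$$
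satisfy $Q_a\ne0$. At least $a-i\ge a_1$ of the $j_k$ are equal to $n$.

Reduce at the generic point of $M_\kappa$, so that $\supp V=\Sigma_{\bb}$. By Lemma \ref{psupp}(2), we can choose $\xi_a,\dots,\xi_1\in\Sigma_{\bb}$ successively so that $(\xi_k,\dots,\xi_a)\in\supp Q_{k-1}$. We can give $\xi_k$ transcendence degree at least $j_k$ over the field generated by $\bb$ and the previous choices. When $j_k=n$, we can take it generic on any prescribed component. So $\xi$ can be made full, with transcendence degree at least $d-i$ over $\kappa(\bb)$. As $\bb$ is algebraic over $\kappa(\xi)$, we get $\trdeg\kappa(\xi)\ge d+g-i$. The assertion on holonomic modules follows from Lemma \ref{psupp}(1).
\end{prf}

\subsection{An inversion formula}

In the rest of this section, modules are $\fS$-equivariant and $\tau_i^\fS$ is the invariant part of $\tau_i$. For an admissible $F$ and a complex $Q$ on $Y$, put
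$$K(F)=\RG(M^\circ,F\otimes\cW),\qquad T(Q)=\RG\big(Y,\DR(Q\otimes\cW^\vee)\big)^\fS[d].$$
The first is a complex of $\cD_Y$-modules with cohomology in degrees $[0,2g]$. The second is a complex on the whole scheme $\bM$. We write $T(Q)_\eta$ for its stalk, a complex over the Artin ring $\cO_{\bM,\eta}$. Thus $\tau_i^\fS(Q)=H^{-i}(T(Q)_\eta\otimes^L\C(M))$. By Poincar\'e duality, a morphism $T(Q)|_{M^\circ}\to F$ is the same as a morphism $Q\to K(F)$.

\begin{lem}\label{inv}
The cone of the natural map $T(K(F))_\eta\to F_\eta$ lies in degrees $\le-3$.
\end{lem}
\begin{prf}
We have $T(K(F))=R\mathrm{pr}_{2*}(F\otimes\mathcal P)$, where $\mathcal P$ is the coherent complex on $M^\circ\times\bM$ whose fiber at $(V,V')$ is
$$\mathrm{Sym}^a\big(\RG(X,V\otimes V'^\vee)[2n]\big),$$
up to a line. It lies in degrees $\le0$, and in degrees $\le-a$ off the diagonal $\delta$. The trace gives a map $\mathcal P\to\cO_\delta$.

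We claim that its cone lies in degrees $\le-3$. This suffices. Indeed, over $\eta$ the diagonal is a single point, while the part in degrees $\le-a$ contributes only in degrees $\le2g-a$.

By Nakayama's lemma, the claim can be checked on each $\{V\}\times\bM$. Let $R$ be the complete local ring of $\bM$ at $V$. For an $R$-module $J$ of finite length, the universal local system gives maps
$$\rho^i_J:\Ext^i_R(\C,J)\to\Ext^i(\cW_V,\cW\otimes_RJ)^\fS .$$
Let $J$ exhaust the injective hull of $\C$. By Matlis duality, the claim follows once $\rho^0_J$ and $\rho^1_J$ are bijective for all $J$. By the five lemma and induction on the length, it is enough to show that $\rho^0_\C$ and $\rho^1_\C$ are bijective and that $\rho^2_\C$ is injective.

Write $H^i=H^i(X,\End V)$. By the K\"unneth formula, the targets of these three maps are $\C$, $H^1$ and $\Lambda^2H^1\oplus H^2$. The first two assertions are then clear. By (M3), $R$ is defined by quadrics. So $\Ext^2_R(\C,\C)$ is the quotient of $H^1\otimes H^1$, under the Yoneda product, by the kernel of the cup product $S^2H^1\to H^2$. The map $\rho^2_\C$ sends $u\otimes u'$ to $(u\wedge u',u\cup u')$, which has exactly this kernel.
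\end{prf}

\subsection{Extracting a holonomic module}

A \emph{model} of $F\otimes\cW$ is a bounded coherent complex $\bar\cW$ of $\cO_{\bar M}\boxtimes\cD_Y$-modules which restricts to $F\otimes\cW$ on $M^\circ$ and is supported in $\cI$ in almost every reduction. Then $\bar K=\RG(\bar M,\bar\cW)$ is a coherent complex of $\cD_Y$-modules, supported in $W$.

Any coherent extension of $F\otimes\cW$ without torsion along the boundary is a model. Twisting it by multiples of the boundary exhibits $K(F)$ as a filtered colimit of complexes $\bar K$.

\begin{prop}\label{hol}
\begin{enumerate}
\item For $j\ne g$, the module $\mathcal H^j\bar K$ is negligible. The quotient of $\mathcal H^g\bar K$ by its largest holonomic submodule is negligible.
\item If $Q\subset\mathcal H^g\bar K$ is not negligible, then $\tau_g^\fS(Q)\to\tau_g^\fS(\mathcal H^g\bar K)$ is not zero.
\item Modulo negligible modules, $\mathcal H^g\bar K$ is isomorphic to $\mathcal H^gK(F)$ for the models described above, and it does not change when $\cM^\circ$ shrinks.
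\end{enumerate}
\end{prop}
\begin{prf}
We work in almost every reduction. Let $\xi\in\TT Y$ be full. By Lemma \ref{full}, the part of $\cI$ lying over $\Spec\cO_\xi$ is contained in $A_p\times\TT Y$. Hence
\begin{equation}\label{stalk}
\bar K_\xi=\RG(A_p,F\otimes\cW)_\xi .
\end{equation}
This complex lies in degrees $\le g$. It does not depend on the model or on $\cM^\circ$, which proves (3).

By Lemma \ref{full}, the points of $\Sigma_{\bb}^a$ over $\xi$ are finite in number and full, and they have codimension
$$c=d+g-\trdeg\kappa(\xi).$$
Now $\Sigma_{\bb}^a$ is finite over $Y_{\kappa(\bb)}$, and $F\otimes\cW$ is locally free on $A_p\times Y$. So the local cohomology of $F\otimes\cW$ at one of these points is a direct summand of its local cohomology at a point of codimension $c$ of $Y_{\kappa(\bb)}$. Therefore $\RG_\xi(F\otimes\cW)$ is a single sheaf $\mathcal E$, placed in degree $c$ and flat over $A_p$. By \eqref{stalk},
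\begin{equation}\label{local}
\RG_\xi(\bar K_\xi)=\RG(A_p,\mathcal E)[-c].
\end{equation}
If $\bar K_\xi\ne0$, this complex is nonzero. Then one of the points over $\xi$ lies in the support of $\RG(A_p,F\otimes\cW)$, and Proposition \ref{bound} gives $c\ge g$. Equivalently, $\trdeg\kappa(\xi)\le d$.

(1) Recall that generizations of full points in $W$ are full. Suppose that $\bigoplus_{j<g}\mathcal H^j\bar K$ has a full point in its support. We may take it to be the generic point $\xi$ of a component. The lowest cohomology module of $\bar K_\xi$ then has finite length and lies in degree $<g$. This contradicts \eqref{local}. Similarly, a component of the support of a quotient of $\mathcal H^g\bar K$ which contains a full point has dimension $\le d$. Lemma \ref{psupp}(1) finishes the proof of (1).

(2) Trivialize $F_\eta$ and consider the restriction map $\bar K\to\cW_\eta$. By (1) and Proposition \ref{gv}, its restriction to the truncation in degrees $\le g$ factors through a unique, hence invariant, class
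$$e\in\Hom(\mathcal H^g\bar K,\cW_\eta[g]).$$
We must show that $e|_Q\ne0$. Both $e$ and a relation $e|_Q=0$ would be defined over an affine open subset of $M^\circ$, and would persist in almost every reduction.

As $Q$ is not negligible, we can choose such a reduction in which $\supp Q$ has a full generic point $\xi$. Then $Q_\xi$ is a nonzero submodule of $H^0_\xi(\mathcal H^g\bar K)=H^g_\xi(\bar K)$. So $c=g$, and this group is $H^0(A_p,\mathcal E)$. On it, $e$ induces the restriction to the generic point of $A_p$. This map is injective, since $A_p$ is integral and $\mathcal E$ is flat.
\end{prf}

\begin{prop}\label{simple}
Modulo negligible modules, $\mathcal H^gK(F)$ is isomorphic to a unique simple equivariant holonomic module $N(F)$ which is not negligible. Moreover
\begin{equation}\label{top}
H^iT(N(F))_\eta=0\ \ (i>-g\text{ or }i=-g-1),\qquad H^{-g}T(N(F))_\eta\simeq\C(M).
\end{equation}
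\end{prop}
\begin{prf}
The ring $\cO_{\bM,\eta}$ has finite length. So Proposition \ref{gv} shows that $T(Q)_\eta$ lies in degrees $<-a_2$ when $Q$ is negligible. By Lemma \ref{inv} and Proposition \ref{hol}, \eqref{top} therefore holds for any module isomorphic to $\mathcal H^gK(F)$ modulo negligible ones.

We work in the quotient category. The functor $\tau_g^\fS$ is defined on it, and it is right exact on holonomic objects. The object $Q=\mathcal H^g\bar K$ is holonomic, and $\tau^\fS_g(Q)$ is a line. Suppose that $Q$ has a nonzero proper subobject $Q'$. Let $Q''$ be a simple quotient of $Q/Q'$, represented by a simple equivariant holonomic module. By Proposition \ref{hol}(2) and right exactness, $\tau_g^\fS(Q'')=0$.

Now dualize. The complex
$$\bar\cW'=R\mathcal Hom(\bar\cW,\cO_{\bar M}\boxtimes\cD_Y)\otimes(\omega_{\bar M}\boxtimes\omega_Y^{-1})[d]$$
is a model for the component of dual connections and for the line bundle $\omega_{\cM^\circ/\mathbb A^1}\otimes F^{-1}$. This line bundle is admissible, as $A$ is an abelian variety. By Serre duality, $\RG(\bar M,\bar\cW')=\DD\bar K[-2g]$. Duality preserves negligibility, by Lemma \ref{psupp}(1). So $\DD Q''$ is a nonzero subobject of $\mathcal H^g\RG(\bar M,\bar\cW')$. Proposition \ref{hol}(2) and Poincar\'e duality give, for general $V$,
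$$H^{g-d}\big(Y,\DR(Q''\otimes\cW_V^\vee)\big)^\fS\neq0 .$$

The module $Q''\otimes\cW_V^\vee$ is semisimple. Indeed $\cW_V$ remains semisimple on a resolution of each component of the support of $Q''$ in $Y$ \cite{Sim92}, and tensor products of semisimple connections are semisimple. Hard Lefschetz for an $\fS$-invariant ample class now gives $\tau_g^\fS(Q'')\ne0$. This is a contradiction, so $Q$ is simple.
\end{prf}

\begin{lem}\label{liouville}
If $\cM^\circ$ is admissible, every regular function on $M^\circ$ is constant.
\end{lem}
\begin{prf}
Such a function acts on $K(\cO)$, hence on $N(\cO)$ in the quotient category, where it acts by a scalar. By Lemma \ref{inv}, it acts on $\tau_g^\fS(N(\cO))=\C(M)$ by multiplication.
\end{prf}

\subsection{Uniqueness}

\begin{prop}\label{unique}
Let $\Lambda\subset T^*Y$ be a closed conic Lagrangian subvariety. There is a countable list of modules $N(F)$ with the following property. Every equivariant holonomic module $Q$ with $\Ch(Q)\subset\Lambda$ and $\dim\tau_g^\fS(Q)=1$ has a constituent in the list.
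\end{prop}
\begin{prf}
Choose an invariant good filtration on $Q$. Using the Rees module in place of $Q$ in the definition of $T$, we get a $\Gm$-equivariant bounded coherent complex $\mathbf T$ on $\cM$. Its restriction to $\hbar=1$ is that of $T(Q)$. On $\hbar=0$ it is the cohomology of the Higgs complex of $\mathrm{gr}\,Q\otimes\cW^\vee$. Hence
$$\RG(A,\ell^{-1}\otimes\mathbf T|_A)=0$$
unless $\Lambda$ meets $\Theta_\ell$. By Proposition \ref{theta}(2), this happens only for $\ell$ in a finite set $\Xi$ depending on $\Lambda$.

By Fourier--Mukai duality \cite{Muk2}, the cohomology sheaves of $\mathbf T|_A$ are iterated extensions of elements of $\Xi$. Such bundles are stable under kernels and cokernels. The Bockstein spectral sequence for $\hbar$ starts from $\mathcal H^i(\mathbf T|_{\cM_0})$, has $\cO$-linear differentials, and converges to the restrictions of the sheaves $F^i=\mathcal H^i(\mathbf T)/\hbar\text{-torsion}$. So $F^i|_A$ is also an iterated extension of elements of $\Xi$. As $F^i$ has no $\hbar$-torsion, it is locally free on an admissible open set $\cM^\circ$.

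The rank of $F^{-i}$ is $\dim\tau_i^\fS(Q)$. By Proposition \ref{gv}, it is zero for $i<g$. So $F=F^{-g}$ is an admissible line bundle with $F|_A\in\Xi$, and we have a map $T(Q)|_{M^\circ}\to F[g]$ which is nonzero at $\eta$. Its adjoint $Q[-g]\to K(F)$ is nonzero on $\tau_0^\fS$. The other cohomology modules of $K(F)$ being negligible, $Q\to\mathcal H^gK(F)$ is nonzero on $\tau_g^\fS$. Its image is thus not negligible, and $N(F)$ is a constituent of $Q$.

It remains to count the possible $F$. Each of them extends to a fixed smooth projective compactification $\tilde\cM$ of $\cM$, whose N\'eron--Severi group is countable. So it suffices to show that $\Pic^0(\tilde\cM)\to\Pic^0(A)$ has finite kernel.

Otherwise the kernel contains a nonzero abelian variety. Dually, there is a nonconstant morphism from $\tilde\cM$ to an abelian variety which contracts $A$. It is $\Gm$-invariant, and it sends $\cA$ to a single scheme point. The preimage in $\cM$ of an affine neighborhood of this point is admissible and carries nonconstant invariant functions. This contradicts Lemma \ref{liouville}.
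\end{prf}

The perverse sheaf $\DR(N(\cO))$ is the de Rham complex of an equivariant \emph{regular} holonomic module $Q$. The groups $H^*(Y,\DR(Q\otimes\cW_V^\vee))$ only depend on the de Rham complex, so $\dim\tau_g^\fS(Q)=1$. By Proposition \ref{unique}, some $N(F)$ is a constituent of $Q$, and is therefore regular. We fix such a module and call it $N$. Together with Propositions \ref{abelian}, \ref{simple} and \ref{unique}, this proves Theorem \ref{kernel}.

The vanishing in degree $-g-1$ in \eqref{top} allows us to follow $N$ along a deformation.

\begin{prop}\label{deform}
Let $R$ be the local ring of a smooth complex curve at a point $0$, with uniformizer $s$. Let $\cN_R$ be a torsion free equivariant perverse sheaf of $R$-modules on $Y$, with $\cN_R/s\simeq\DR(N)$. Spread it out over a neighborhood of $0$. Then all but finitely many of its fibers have a constituent in a fixed countable list of simple equivariant perverse sheaves.
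\end{prop}
\begin{prf}
Consider the bounded coherent complex $\RG(Y,\cN_R\otimes\cW^\vee)^\fS[d]$ on $M_B\times\Spec R$. Property \eqref{top} spreads out to a neighborhood of $\eta$. By (M1), it also holds at the generic point $\eta_B$ of the corresponding Betti component.

Localize the complex at $(\eta_B,0)$. By Nakayama's lemma it has no cohomology in degrees $>-g$, and its $H^{-g}$ is a nonzero cyclic module. This module has no $s$-torsion, because the reduction modulo $s$ has no cohomology in degree $-g-1$. So its fiber at the generic point has dimension one. Hence the general fiber of $\cN_R$ corresponds to a regular holonomic module with $\dim\tau_g^\fS=1$. These modules are constructible for one stratification, and Proposition \ref{unique} applies.
\end{prf}

\section{Proof of Theorem \ref{main}}

\subsection{Integration over the curve}

Let $\iota:X^{a_1}\times C^{a_2}\to Y$ be the inclusion, and let $\mathrm{pr}$ be the projection to $X^{a_1}$.

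\begin{prop}\label{curve}
For very general $V\in M$, the module $V^{\boxtimes a_1}$ is a constituent of a cohomology module of $\mathrm{pr}_*(L\iota^*N\otimes(V^\vee|_C)^{\boxtimes a_2})$.
\end{prop}
\begin{prf}
Let $V$ be the generic connection, over an algebraic closure $k$ of $\C(M)$. For a complex $Q$ on $Y$, put
$$\Phi(Q)=\mathrm{pr}_*\big(L\iota^*Q\otimes(V^\vee|_C)^{\boxtimes a_2}\big).$$
Negligibility makes sense on $X^{a_1}$. We apply it to modules over $k$ by viewing them as modules over $\C$. The simple module $V^{\boxtimes a_1}$ is not negligible. Indeed its nonzero coherent submodules have $\tau_0\ne0$, and the proof of Proposition \ref{gv} applies with $a=a_1$.

\emph{Step 1. If $Q$ is coherent, negligible and supported in $W$, then the cohomology of $\Phi(Q)$ is negligible.} Use the de Rham complex of $C^{a_2}$, finite locally free resolutions of its terms on $X^{a_2}$, and a \v Cech complex. In this way $\Phi(Q)$ is built from summands of direct sums of the $\cD_{X^{a_1}}$-modules $\Gamma(U',Q)$, where $U'\subset X^{a_2}$ is affine with trivial canonical bundle.

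Embed $U'$ in an affine space and replace $Q$ by its direct image. Filter it using the Bernstein filtration in the variables of this affine space. The terms $Q_\nu$ are coherent over $\cD_{X^{a_1}}$, and the graded module is coherent over a polynomial ring over $\cD_{X^{a_1}}$. By generic flatness, all the maps $Q_\nu\to Q$ remain injective in almost every reduction. So $\supp Q_\nu$ lies in the closure of the projection of $\supp Q$ to $\TT X^{a_1}$. If this closure contained a full point, then by Lemma \ref{full} so would the projection itself. By the same lemma, $\supp Q\subset W$ would contain a full point. Hence each $Q_\nu$ is negligible.

\emph{Step 2. A cohomology module of $\Phi(K(F))$ maps onto $V^{\boxtimes a_1}$.} Up to a shift and a twist by a line bundle on $M^\circ$, this complex is
$$\RG\big(M^\circ_k,\ \cV^{\boxtimes a_1}\otimes\RG_{dR}(C,\cV\otimes V^\vee)^{\otimes a_2}\big).$$
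Since $\pi_1(C)\to\pi_1(X)$ is onto, $H^2_{dR}(C,V'\otimes V^\vee)$ vanishes for $V'\neq V$ and is a line for $V'=V$. So the cohomology sheaves of the complex on $M_k^\circ$ in degrees $>a_2$ are supported at the point $V$. The top one, in degree $2a_2$, maps onto $V^{\boxtimes a_1}$. As $a_2>2g$, it is the cohomology of the total complex in that degree.

All coherent subquotients of the modules $\mathcal H^jK(F)$ are supported in $W$. By Step 1 and Proposition \ref{simple}, $\Phi(K(F))$ and $\Phi(N)[-g]$ have the same cohomology modulo negligible modules. Step 2 now gives the result.
\end{prf}

\subsection{From the kernel to a rigid local system}

Let $G$ be a simply connected projective manifold on which $\fS$ acts freely. Such manifolds exist in every dimension $\ge2$ \cite{Ser}. The perverse sheaf $\DR(N)\boxtimes\C_G[\dim G]$ descends to a simple perverse sheaf $\cN$ on $Y^\natural=(Y\times G)/\fS$. We choose $\dim G$ so that the support of $\cN$ has \emph{odd} dimension $t$. Fix a Whitney stratification of this support adapted to $\cN$, with open stratum $S_0$.

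Embed $Y^\natural$ in a projective space, and re-embed the latter in $\PP$ by forms of a degree high enough to separate the $3$-jets at any three points. Let $\PP^\vee$ be the dual space. We use the following properties of the Radon transform \cite{Bry}, over any field of coefficients of characteristic zero. It is an equivalence between the categories of perverse sheaves on $\PP$ and $\PP^\vee$, modulo constant sheaves. It matches projectivized characteristic varieties, through the incidence variety.

For any subvariety of $Y^\natural$, the general tangent hyperplane has a nondegenerate contact, so the dual variety is a hypersurface. Let $\Delta_j$ be the dual of the stratum $S_j$, and $\Delta=\bigcup\Delta_j$. By the Picard--Lefschetz formula, the transform of $\cN$ has nonzero vanishing cycles along $\Delta_0$, with monodromy $(-1)^t=-1$. So its nonconstant constituent is $\IC(\LL)$, for an irreducible local system $\LL$ on $\PP^\vee\setminus\Delta$. If $\gamma_j$ is a meridian of $\Delta_j$, then $\gamma_0^2$ acts trivially on $\LL$.

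Let $\mathcal R$ be the locally closed set of irreducible local systems on $\PP^\vee\setminus\Delta$ which have the same rank as $\LL$, on which each $\gamma_j-1$ has the same rank as on $\LL$, and on which $\gamma_0^2=1$.

\begin{prop}\label{isolated}
The point $\LL$ is isolated in $\mathcal R$.
\end{prop}
\begin{prf}
Otherwise there is a nonconstant family $\LL_s\in\mathcal R$ over a smooth curve, with $\LL_0=\LL$. Let $R$ be the local ring at $0$ and $k$ its fraction field. Let $\cN_k$ be the nonconstant simple perverse sheaf on $\PP$ corresponding to $\IC(\LL_k)$. Both sheaves have torsion free $R$-lattices, being subquotients of sheaves defined over $R$. The constituents of the reduction of a lattice do not depend on the lattice, and their formation is local and compatible with the Radon transform. We shall show that a lattice $\cN_R$ of $\cN_k$ reduces to $\cN$.

\emph{Step 1. Hyperplanes tangent to $S_0$.} Fix $z\in S_0$, and consider the linear space of hyperplanes tangent to $S_0$ at $z$. The conditions imposed on jets at distinct points are independent. So, outside a subset of codimension two, such a hyperplane $H$ is of one of three types.
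\begin{enumerate}[(i)]
\item Its only stratified critical point is $z$, which is nondegenerate.
\item Its only stratified critical point is $z$, which is of type $A_2$.
\item It has exactly two stratified critical points, $z$ and $z'$, both nondegenerate in the stratified sense.
\end{enumerate}
Near $H$, the hypersurface $\Delta$ is respectively smooth, the product of a cuspidal curve with a manifold, or the union of two transverse smooth branches.

\emph{Step 2. The reduction of $\IC(\LL_k)$ equals $\IC(\LL)$ near such an $H$, and near the general point of each $\Delta_j$.} At a smooth point of $\Delta$, this holds because $\gamma_j-1$ has constant rank. In case (ii), the local fundamental group is the braid group on three strands, generated by conjugates of $\gamma_0$. It acts through $\fS_3$, so the family is locally constant. In case (iii), split $\LL_R$ locally into the two eigenspaces of $\gamma_0$. The rank of $\gamma_j-1$, for the other branch, is semicontinuous on each summand and constant on the sum. So it is constant on each summand. The intersection complex of each summand is an exterior product, and we are reduced to the smooth case.

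\emph{Step 3. The support of $\cN_k$ is $\bar S_0$.} The sheaf $\cN$ occurs exactly once in $\cN_R/s$. Let $\cN'$ be another constituent. Either it is constant, or its transform has support of codimension $\ge2$ and vanishes near the hyperplanes of Step 1. In both cases
$$\dim\big(\Ch(\cN')\cap T^*_{S_0}\PP\big)\le\dim\PP-2 .$$
For perverse sheaves $\mathcal F$ and $\mathcal G$, the complex $\mu hom(\mathcal F,\mathcal G)[\dim\PP]$ is perverse and supported on the intersection of the characteristic varieties \cite[Cor.~10.3.20]{KS}. Hence $\mathcal Ext^i(\cN',\C_{S_0}[t])=0$ near $S_0$ for $i<2$. Equivalently, the stalk of $\cN'$ at a general point $z\in S_0$ lies in degrees $\le-t-2$.

The stalk of $\cN$ at $z$ is nonzero and concentrated in degree $-t$. So the stalk of $\cN_R/s$ has nonzero top cohomology in degree $-t$, and no cohomology in degree $-t-1$. It follows that $\mathcal H^{-t}(\cN_R)_z$ is free and nonzero. As $\cN_k$ is simple, its support is $\bar S_0$.

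\emph{Step 4. Conclusion.} Every $\cN'$ is now supported in $Y^\natural$. It is therefore not constant, and the characteristic variety of its transform contains the conormal variety of a hypersurface. This contradicts the bound on the support of the transform. So there is no $\cN'$, and $\cN_R/s=\cN$.

By Nakayama's lemma, $\cN_R$ has the same microsupport as $\cN$. Its pull-back to $Y\times G$ is thus locally constant along $G$. As $G$ is simply connected, it comes from an equivariant perverse sheaf on $Y$ which reduces to $\DR(N)$. By Proposition \ref{deform} and the Radon transform, the $\LL_s$ fall into countably many isomorphism classes. This is absurd.
\end{prf}

\begin{prop}\label{rigid}
The local system $\LL$ is rigid.
\end{prop}
\begin{prf}
We only have to check the conditions on the monodromy at infinity and on the determinant. We use Brieskorn's argument \cite{Bri}. The set $\mathcal R$ is defined over $\Q$, so its isolated points are algebraic. Hence the eigenvalues of $\gamma_j$ on $\LL$ are algebraic numbers.

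Let $\mu$ be an exponent along $\Delta_j$ of the regular connection attached to $\LL$. The construction of this connection from $(X,\cM,F)$ and the projective embedding is algebraic. So, for $\sigma\in\mathrm{Aut}(\C)$, Proposition \ref{isolated} applies to the conjugate data, and $\exp(2\pi i\sigma(\mu))$ is algebraic. Thus $\mu$ has countably many conjugates, and is algebraic. By the Gelfond--Schneider theorem, $\mu$ is rational.

The $\gamma_j$ are therefore quasi-unipotent. By \cite{Kas}, so are the local monodromies on a normal crossings compactification. Since the $\gamma_j$ generate $H_1(\PP^\vee\setminus\Delta,\mathbb Z)$, the determinant has finite order.
\end{prf}

\subsection{End of the proof}

Apply the preceding constructions to the component $M^\vee$ of dual local systems. Then take the Verdier dual of Proposition \ref{curve}. For very general $V\in M$, we find that $V^{\boxtimes a_1}$ is a constituent of
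$$R\mathrm{pr}_*\big(\iota^*\DD\DR(N)\otimes(V^\vee|_C)^{\boxtimes a_2}\big).$$
This complex is locally constant on a dense Zariski open set which does not depend on $V$. Fix the last $a_1-1$ coordinates at a general point $x'$, and choose $w\in G$. Define
$$u:X\times C^{a_2}\to Y^\natural\subset\PP,\qquad u(x,c)=[(x,x',c),w].$$
By proper base change, over a dense open set $U\subset X$, the local system $V$ is a subquotient of the direct image of $u^*\DD\cN\otimes(V^\vee|_C)^{\boxtimes a_2}$.

By Radon inversion and the decomposition theorem, $\DD\cN$ is a shifted direct summand of the transform of $\IC(\LL^\vee)$. The local system $\LL^\vee$ is rigid, and we rename it $\LL$. Put $m=a_2$ and
$$Z=\{(x,c,H)\in X\times C^m\times\PP^\vee:\ u(x,c)\in H\}.$$
This is a projective bundle over $X\times C^m$. Let $f$, $c_i$ and $q$ be the projections, and shrink $U$ so that $f$ is a stratified fibration over it. Base change and the projection formula give the conclusion of Theorem \ref{main} for very general $V$. So it holds at the geometric generic point of the Betti component.

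Any $V_0\in M$ is the reduction of a local system $V_R$ over a discrete valuation ring $R$, whose generic fiber lies over this generic point. Consider the direct images formed with $V_R^\vee$, and divide them by their torsion. We get lattices whose reductions are subquotients of the direct images formed with $V_0^\vee$. After a finite extension of $R$, a lattice in the generic fiber of $V_R|_U$ is a subquotient of one of them. By the Brauer--Nesbitt theorem, this lattice reduces to the irreducible local system $V_0|_U$. This completes the proof of Theorem \ref{main}.

We now deduce the Corollary. If $V$ is an isolated point of $\bM$, then $b_1(X)=0$, so $V$ is rigid and we take $m=0$. Otherwise apply Theorem \ref{main}. If $\LL$ is of geometric origin, the decomposition theorem makes $\IC(\LL)$ a shifted summand of $R\pi_*\C$, for a morphism $\pi:Z'\to\PP^\vee$ from a projective manifold. By base change, we may replace $Z$ by $Z\times_{\PP^\vee}Z'$ and omit the factor $q^*\IC(\LL)$. The spectral sequence of a proper hypercovering by smooth projective varieties then replaces this fiber product by a projective manifold.

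Several questions remain. We have not proved that $\LL$ is of geometric origin, and the Corollary is conditional on this. The local systems on $C$ which enter Theorem \ref{main} range over a subvariety of the character variety of $C$, and we do not know whether $M$ is always dominated by a product of full character varieties of curves. Finally, the extension to quasi-projective $X$ would require letting the local monodromy vary, which is not done here.

\end{document}
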